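\documentclass[10pt]{amsart}
\usepackage[a4paper,total={6in,8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\abar}{\overline{a}}
\newcommand{\bbar}{\overline{b}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\js}{\langle v_*\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
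\newtheorem{remark}{Remark}

\begin{document}

\title[Return to equilibrium for the Landau-Fermi-Dirac equation]{Uniform bounds and return to equilibrium for large solutions of the Landau-Fermi-Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inhomogeneous Landau-Fermi-Dirac equation with Coulomb potential in the whole space, for a gas that is in a Fermi-Dirac equilibrium at spatial infinity. The initial data may be arbitrarily large, provided they have finite relative entropy and decay rapidly in velocity. We prove that the weighted supremum norms of the solution are bounded uniformly in time, in terms of the data alone, and that the solution converges to the equilibrium in all these norms. No bound on the solution that is uniform in time is assumed.

The proof couples a De Giorgi iteration at bounded velocities with a moment estimate for the fast particles. Both rest on a dispersive inequality that follows from compensated integrability and the Pauli principle.
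\end{abstract}

\maketitle

\section{Introduction}

Landau's kinetic equation \cite{Landau} describes a plasma whose particles are deflected by many weak Coulomb collisions. If the particles are fermions, a collision can only send them to unoccupied states. Their distribution $f(t,x,v)$, with $x,v\in\R^3$, then solves the Landau-Fermi-Dirac (LFD) equation
\begin{equation}\label{eq:lfd}
\partial_t f+v\cdot\nabla_x f=\Div_v\int a(v-v_*)\big(f_*(1-\varepsilon f_*)\nabla_v f-f(1-\varepsilon f)\nabla_{v_*}f_*\big)\,dv_*.
\end{equation}
Here $f_*=f(t,x,v_*)$, $\varepsilon>0$ is the quantum parameter, and
\[
a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\]
Solutions obey the Pauli bound $0\le f\le\varepsilon^{-1}$. The $H$-theorem suggests that they relax to a Fermi-Dirac distribution
\[
\M(v)=\big(\varepsilon+e^{c_1+c_2|v-u|^2}\big)^{-1},\qquad c_1\in\R,\ c_2>0,\ u\in\R^3 .
\]

For the classical equation, $\varepsilon=0$, the only global solutions known for general large data are the renormalized solutions with defect measure of Villani \cite{Villani}, which build on the compactness theorem of Lions \cite{Lions1}. For $\varepsilon>0$, Sampaio constructed global weak solutions \cite{S1} and proved that they converge to Villani's solutions as $\varepsilon\to0$ \cite{S2}. Golding and Henderson \cite{GH} then showed that the Pauli bound rules out blow-up in finite time, and obtained global smooth solutions on the torus. Their key estimate, valid on the torus and in the whole space, is
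\begin{equation}\label{eq:GH}
f(t,x,v)\le e^{C_mt}\,|v|^{-m}\,\big\|(1+|v|^2)^{m/2}f_0\big\|_{L^\infty}.
\end{equation}

Much less is known about the behavior for large times. Convergence to equilibrium has been proved for spatially homogeneous solutions \cite{ABDL,ABL,GGZ} and for small perturbations of an equilibrium; see \cite{Guo} for the classical equation and \cite{LMY} for the quantum one. For large inhomogeneous solutions of classical collisional equations, the theorem of Desvillettes and Villani \cite{DV2} gives convergence under the assumption of bounds that are uniform in time. The estimate \eqref{eq:GH} does not provide such bounds, since it allows the density and the temperature to become infinite as $t\to\infty$. Golding and Henderson point this out, and identify the improvement of the time dependence as the first step toward an unconditional theory.

In this article we solve this problem in the whole space, for a gas that is in equilibrium at spatial infinity. As in Lions' work on the Boltzmann equation \cite{Lions2}, the condition at infinity is that the entropy relative to $\M$ be finite. We show that the exponential in \eqref{eq:GH} can be replaced by a constant, and that every solution returns to $\M$ uniformly in $x$ and $v$. The initial perturbation can be of any size, and it can contain regions of vacuum and regions of saturation. To our knowledge, this is the first result of this kind for an inhomogeneous Landau equation with Coulomb potential and data of arbitrary size.

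\section{Preliminaries and main result}

Replacing $f$ by $\varepsilon f(\varepsilon t,\varepsilon x,v)$ and changing the Galilean frame, we take $\varepsilon=1$ and $u=0$. Gradients, divergences and convolutions act on $v$ unless otherwise indicated. We write
\[
\T=\partial_t+v\cdot\nabla_x,\qquad F=f(1-f),\qquad w=f-\M,\qquad \|g\|_m=\esssup_{x,v}\jv^m|g|,
\]
where $\jv=(1+|v|^2)^{1/2}$. With $b(z)=\Div a(z)=-2z/|z|^3$, equation \eqref{eq:lfd} becomes
\begin{equation}\label{eq:div}
\T f=\Div J,\qquad J=\abar\nabla f-F\bbar,\qquad \abar=a*F,\quad \bbar=b*f,
\end{equation}
and we have $\Div\bbar=-8\pi f$. The relative entropy density and the entropy dissipation are
\begin{gather*}
\eta=f\log\frac f\M+(1-f)\log\frac{1-f}{1-\M},\\
d=\int FF_*\,a(v-v_*)\Big(\frac{\nabla f}F-\frac{\nabla_{v_*}f_*}{F_*}\Big)\cdot\Big(\frac{\nabla f}F-\frac{\nabla_{v_*}f_*}{F_*}\Big)\,dv_*,
\end{gather*}
where $\nabla f/F$ is read as $0$ on the set $\{F=0\}$.

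\begin{definition}\label{def}
A function $f:[0,\infty)\times\R^6\to[0,1]$ in $C([0,\infty);L^1_{loc}(\R^6))$ is a \emph{finite entropy solution} with initial data $f_0=f(0)$ if the following hold.
\begin{enumerate}
\item $\sup_{t\le T}\|f(t)\|_m<\infty$ for all $T$ and $m$.
\item $\nabla f\in L^2_{loc}((0,\infty)\times\R^6)$, and \eqref{eq:div} holds in the sense of distributions.
\item For every $t\geq0$,
\[
\iint\eta(t)\,dxdv+\frac12\int_0^t\!\!\iint d\,dxdvds\le H_0:=\iint\eta(0)\,dxdv<\infty .
\]
\end{enumerate}
\end{definition}

The first condition is qualitative and says nothing about large times. The third is the $H$-theorem. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $q<\infty$ with the following property. For every $m\ge0$ there exists $m'$ such that every finite entropy solution satisfies
\begin{equation}\label{eq:main}
\sum_{j=0}^\infty\ \sup_{j\le t\le j+1}\|f(t)-\M\|_m^q\le C,
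\end{equation}
where $C$ depends only on $m$, on $\M$, and on upper bounds for $H_0$ and $\|f_0\|_{m'}$. In particular,
\[
\sup_{t\ge0}\|f(t)\|_m<\infty\qquad\text{and}\qquad\lim_{t\to\infty}\|f(t)-\M\|_m=0 .
\]
\end{theorem}

Thus the local mass, momentum and energy are bounded for all time, and they converge to their equilibrium values uniformly in $x$. The diffusion matrix $\abar$ converges uniformly to that of $\M$. Since $\eta\ge2w^2$, we also get $f(t)-\M\to0$ in $L^r(\R^6)$ for every $r>2$.

The existence theorem of \cite{GH} is stated on the torus. We deduce from it the version we need.

\begin{theorem}\label{thm:exist}
Let $0\le f_0\le1$ satisfy $H_0<\infty$ and $\|f_0\|_m<\infty$ for all $m$. Suppose that $\delta\le f_0\le1-\delta$ on some ball of $\R^6$, for some $\delta>0$. Then there exists a finite entropy solution with initial data $f_0$.
\end{theorem}

The condition on the ball is automatic when $f_0$ is continuous. For example, both theorems apply to every continuous $0\le f_0\le 1$ that coincides with $\M$ outside a compact subset of $\R^6$.

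\begin{remark}
The proof uses the fact that fast particles leave for spatial infinity, and it does not cover the torus. The constants degenerate as $\varepsilon\to0$, so we obtain no new information on the classical equation. The decay in \eqref{eq:main} is algebraic only in a summed sense, and we have not tried to optimize $q$. We make no claim of uniqueness, and Theorem \ref{thm:main} does not need it.
\end{remark}

The difficulty is a possible feedback between slow and fast particles. Fast particles can make $\abar$ very large on small sets, where $f$ may be pushed far from $\M$. On such sets the friction that should slow the fast particles down may be absent. The Pauli factor $1-f$ can also block this friction. We prove two estimates that control each other. Let $\B$ be the set of points $(t,x)$ where $f$ is not uniformly close to $\M$ at bounded velocities, and let $Z$ measure a moment of order five of the fast particles. Then, schematically,
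\[
Z\le C(1+|\B|),\qquad |\B|\le C_{L}+CL^{-1/6}Z\quad\text{for every large }L.
\]
Choosing $L$ large bounds both quantities on the whole time axis.

Our dispersive tool is Serre's compensated integrability \cite{Serre1,Serre2}, which needs no ellipticity. It was applied to kinetic equations in those papers and in \cite{Wang}. Serre and Silvestre \cite{SS} combined it with a De Giorgi iteration for conservation laws. De Giorgi's method for kinetic equations with bounded, uniformly elliptic coefficients is developed in \cite{GIMV}, and the use of Lebesgue norms of the coefficients goes back to the elliptic theory \cite{Trudinger}.

Section \ref{sec:tools} collects the basic inequalities. Section \ref{sec:bulk} treats bounded velocities and Section \ref{sec:tail} treats the fast particles. Theorem \ref{thm:main} is proved in Section \ref{sec:proof1}, and Theorem \ref{thm:exist} in Section \ref{sec:proof2}.

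\section{Truncations and dispersion}\label{sec:tools}

Until the end of Section \ref{sec:proof1}, $f$ is a finite entropy solution. The constants $C,c>0$ may depend on $\M$ and on an upper bound for $H_0$. The letter $\kappa\geq1$ denotes an absolute exponent, which may grow from line to line. The letter $L$ denotes a number in $\{1,2,4,\dots\}$. We fix cutoffs $0\le\chi_L\le1$ that equal $1$ on $\{L\le\jv\le2L\}$, are supported in $\{L/2\le\jv\le4L\}$, and satisfy $|\nabla^j\chi_L|\le CL^{-j}$ for $j\le2$.

We shall use three consequences of the definitions of $\eta$ and $d$:
\begin{equation}\label{eq:entropy}
\eta\ge2w^2,\qquad \eta\ge cf\jv^2\ \text{ where }f\ge e^2\M^{1/2},\qquad |J\cdot\xi|^2\le d\;\abar\xi\cdot\xi\quad(\xi\in\R^3).
\end{equation}
The first is Pinsker's inequality. The second follows from $\eta\ge f\log(f/\M)-f$. The third is the Cauchy-Schwarz inequality applied to $J=\int FF_*\,a(v-v_*)(\nabla f/F-\nabla_{v_*}f_*/F_*)\,dv_*$.

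\subsection{The coefficients}
We measure the size of the coefficients by
\[
\alpha(t,x)=1+\int\frac f{\jv}\,dv,\qquad\gamma(t,x)=1+\int\frac F{\jv}\,dv .
\]
Let $\delta_*=\frac12\inf_{B_1}\min(\M,1-\M)$. We call $(t,x)$ \emph{nondegenerate} if $|w(t,x,\cdot)|\le\delta_*$ on at least half of $B_1$.

\begin{lemma}\label{lem:coef}
We have $\gamma\le\alpha\le C+C\int\eta\,dv$ and
\begin{equation}\label{eq:upper}
|a|*F\le C\jv\gamma,\qquad |b|*f\le C\jv\alpha^{1/2}.
\end{equation}
At a nondegenerate point,
\begin{equation}\label{eq:ell}
\abar\xi\cdot\xi\ge c\jv^{-3}\big(|v\times\xi|^2+|\xi|^2\big).
\end{equation}
At such a point, for $g\in H^1(\R^3)$, $L\ge4$ and $\lambda\ge1$, we also have
\begin{align}
L^{-5/3}\|\chi_Lg\|_{L^6}^2&\le C\int_{\supp\chi_L}\big(\abar\nabla g\cdot\nabla g+L^{-3}g^2\big)dv,\label{eq:sobshell}\\
\gamma^{5/8}\|g\|_{L^6}^2&\le C\lambda^5\int\abar\nabla g\cdot\nabla g\,dv\qquad\text{if }\supp g\subset \overline{B}_\lambda.\label{eq:sobball}
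\end{align}
\end{lemma}

\begin{proof}
Write $z=v-v_*$. The bound on $\alpha$ follows from \eqref{eq:entropy}. Since $f\le1$, and $\js\le C\jv|z|$ when $|z|\ge1$, we get $|a|*F\le C\jv\gamma$ and $|a|*f\le C\jv\alpha$. Splitting at $|z|=r$ gives $|b|*f\le Cr+Cr^{-1}|a|*f$, and we optimize in $r$. This proves \eqref{eq:upper}.

At a nondegenerate point, $F\ge\delta_*^2$ on a set $E\subset B_1$ of at least half the measure of $B_1$. By compactness, if $|y|^2+|\xi|^2=1$, the nonzero affine map $v_*\mapsto y-v_*\times\xi$ has modulus at least $c$ on three quarters of $B_1$. Hence
\[
\int_E|z\times\xi|^2dv_*\ge c\big(|v\times\xi|^2+|\xi|^2\big).
\]
As $a(z)\xi\cdot\xi=|z\times\xi|^2/|z|^3$, this gives \eqref{eq:ell}, which is the classical lower bound of \cite{DV1}.

For a constant positive matrix $P$, a linear change of variables in Sobolev's inequality gives
\begin{equation}\label{eq:affine}
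(\det P)^{1/3}\|g\|_{L^6}^2\le C\int P\nabla g\cdot\nabla g\,dv.
\end{equation}
Cover $\supp\chi_L$ by a fixed number of polar charts, with the angles multiplied by $L$. In each chart apply \eqref{eq:affine} with $P=\mathrm{diag}(L^{-1},L^{-1},L^{-3})$, the last entry being the radial one. The cutoffs cost $CL^{-3}g^2$, and $P\nabla g\cdot\nabla g\le C\abar\nabla g\cdot\nabla g$ by \eqref{eq:ell}. This proves \eqref{eq:sobshell}.

Finally, define the matrix $P_0$ by $P_0\xi\cdot\xi=\int F_*\js^{-3}|v_*\times\xi|^2dv_*$. Its eigenvalues are at most $\frac12\tr P_0$, so two of them are at least $\frac14\tr P_0$. Since $1+\tr P_0\ge c\gamma$, we get $\det(I+P_0)\ge c\gamma^2$. For $|v|\le\lambda$ we have $|z|\le2\lambda\js$, and therefore
\[
P_0\xi\cdot\xi\le16\lambda^3\,\abar(v)\xi\cdot\xi+2\lambda^2|\xi|^2\int F_*\js^{-3}dv_* .
\]
Splitting at $\js=1+\gamma$ shows that the last integral is at most $C\log(1+\gamma)$. With \eqref{eq:ell}, this yields $I+P_0\le C\lambda^5\log(1+\gamma)\,\abar(v)$. Now \eqref{eq:sobball} follows from \eqref{eq:affine}, because $5/8<2/3$.
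\end{proof}

\subsection{Truncated equations}
Both $J$ and $\nabla f$ are in $L^2_{loc}$. Mollification in $(t,x)$ therefore justifies the chain rule in \eqref{eq:div}, as in the proof of \cite[Proposition 1]{S2}. We write $\int\zeta\,\T g\,dv$ for the distribution $\partial_t\int\zeta g\,dv+\Div_x\int v\zeta g\,dv$. For a smooth function $\omega$, set
\begin{equation}\label{eq:Y}
\begin{split}
Y_\omega&=\Div\big(\abar\nabla\omega-\omega(1-\omega)\bbar\big)\\
&=\abar:\nabla^2\omega+\big(b*F-(1-2\omega)\bbar\big)\cdot\nabla\omega+8\pi f\omega(1-\omega).
\end{split}
\end{equation}

\begin{lemma}\label{lem:trunc}
Let $g=(f-\omega)_\pm\geq 0$. There is a nonnegative Radon measure $\nu$ such that
\begin{equation}\label{eq:kato}
\T g+\nu=\Div\big(\abar\nabla g-g(1-f-\omega)\bbar\big)\pm\one_{g>0}(Y_\omega-\T\omega).
\end{equation}
Suppose moreover that $\omega$ depends only on $v$, and that $|\omega|\le2$ on $\{g>0\}$. If $\zeta\in C^2(\R^3_v)$ and $g\zeta$ has bounded support in $v$, then
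\begin{multline}\label{eq:square}
\Big|\int\zeta\,\T(g^2)\,dv+2\int\zeta\,\abar\nabla g\cdot\nabla g\,dv\Big|\le2\int g|Y_\omega\zeta|\,dv\\
+C\int g^2\Big((|a|*F)|\nabla^2\zeta|+(|b|*f)\big(|\nabla\zeta|+|\zeta\nabla\omega|\big)+f|\zeta|\Big)dv .
\end{multline}
\end{lemma}

\begin{proof}
The function $u=f-\omega$ solves
\[
\T u=\Div\big(\abar\nabla u-u(1-f-\omega)\bbar\big)+Y_\omega-\T\omega .
\]
Apply the chain rule to $\beta_\epsilon(\pm u)$, where $\beta_\epsilon$ is a convex approximation of the positive part, with $\beta_\epsilon''\le2/\epsilon$ supported in $(0,\epsilon)$. The term containing $u\beta_\epsilon''\,\bbar\cdot\nabla u$ tends to zero by dominated convergence. The term $\beta_\epsilon''\,\abar\nabla u\cdot\nabla u\geq0$ converges to a measure $\nu$. This proves \eqref{eq:kato}.

For the second claim, the chain rule gives
\[
\frac12\int\zeta\,\T(g^2)\,dv=-\int\nabla(g\zeta)\cdot\big(\abar\nabla g-g(1\mp g-2\omega)\bbar\big)dv\pm\int gY_\omega\zeta\,dv .
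\]
We have $-\int g\,\abar\nabla g\cdot\nabla\zeta=\frac12\int g^2\Div(\abar\nabla\zeta)$. We also have $g(1\mp g-2\omega)\nabla g=\nabla P+g^2\nabla\omega$, where $P=\frac12(1-2\omega)g^2\mp\frac13g^3$. Integrating $\zeta\bbar\cdot\nabla P$ by parts and using $\Div\bbar=-8\pi f$, we obtain \eqref{eq:square}.
\end{proof}

Take $\omega=\M\pm\delta$ with $0<\delta\le1$, and add the two cases. By \eqref{eq:upper}, the function $g=(|w|-\delta)_+$ satisfies, for $\zeta$ supported in $\overline B_\lambda$ and $\lambda\geq1$,
\begin{equation}\label{eq:local}
\Big|\int\zeta\,\T(g^2)\,dv+2\int\zeta\,\abar\nabla g\cdot\nabla g\,dv\Big|\le C\lambda\|\zeta\|_{C^2}\,(\gamma+\alpha^{1/2})\,\big|\{v\in\supp\zeta:|w|>\delta\}\big| .
\end{equation}

The next lemma is the estimate \eqref{eq:GH} of \cite{GH}. We give a proof for our class of solutions. It does not use the entropy, and it will involve the quantities
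\[
G(v,v_*)=\frac1{\jv^2|v-v_*|}+\frac1{\jv|v-v_*|^2},\qquad\Gamma=f+\int G(v,v_*)f_*\,dv_* .
\]

\begin{lemma}\label{lem:growth}
For $m\ge4$ and $0\le s\le t$, we have $\|f(t)\|_m\le e^{C_m(t-s)}\|f(s)\|_m$.
\end{lemma}

\begin{proof}
Work on a bounded time interval. Let $\omega=\|f(s)\|_me^{\Lambda(t-s)}\jv^{-m}$ and $g=(f-\omega)_+$. The function $g$ has bounded support in $v$. On $\{g>0\}$ we have $\omega<1$ and $|Y_\omega|\le C_m\omega\Gamma$. If $\Lambda\ge C_m\Gamma$ on this set, then \eqref{eq:kato} and Gronwall's lemma, applied to $\iint e^{-\langle x\rangle}g\,dxdv$, give $g=0$.

Using $f\le1$ for $|v-v_*|\le3\jv$, we find $\Gamma\le C+C\jv^{-m}\|f(t)\|_m$. Thus some finite $\Lambda$ is admissible, and so $\|f(t)\|_m\le2\|f(s)\|_m$ for $t-s\le\tau$, with $\tau>0$ independent of $s$. On such an interval, $\Gamma\le C+2C\omega\le3C$ on $\{g>0\}$. Hence $\Lambda$ can be chosen depending only on $m$, and we iterate.
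\end{proof}

\subsection{Compensated integrability}
Serre's theorem \cite{Serre2} (see also \cite[Theorem 3.1]{Wang}) states the following. Let $\mathbb A\in L^1(\R^4)$ take values in the positive semi-definite symmetric $4\times4$ matrices, and suppose that its row-wise divergence is a finite measure. Then
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det\mathbb A)^{1/3}\le C\,\big(|\mathrm{Div}\,\mathbb A|(\R^4)\big)^{4/3}.
\end{equation}

\begin{lemma}\label{lem:disp}
Let $u\in C([t_0,t_1];L^1_{loc}(\R^6))$ satisfy $0\le u\le1$ and vanish for $|v|>\lambda$. Let $\mu=\sup_t\iint u\,dxdv<\infty$. Let $S$ be the sum of the total variations of $\int\T u\,dv$ and $\lambda^{-1}\int v\,\T u\,dv$ on $(t_0,t_1)\times\R^3$. Then
\[
\int_{t_0}^{t_1}\!\!\int\Big(\int u\,dv\Big)^2dxdt\le C\lambda\,\mu^{1/3}(\mu+S).
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $u(t,\lambda x,\lambda v)$, we may assume $\lambda=1$. Let $\mathbb A=\int u\,(1,v)\otimes(1,v)\,dv$ and $\rho=\int u\,dv$. Then $\det\mathbb A=\rho\det P$, where $P=\int u\,(v-\bar v)\otimes(v-\bar v)\,dv$ and $\bar v$ is the mean velocity. After a linear change of $v$ with determinant one, $P$ is a multiple of the identity. Then $3(\det P)^{1/3}=\int u|v-\bar v|^2dv\ge c\rho^{5/3}$, because $u\le1$. Thus $(\det\mathbb A)^{1/3}\ge c\rho^2$.

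We may assume $\mu>0$ and $S<\infty$. By continuity in time, the two measures do not charge any time slice. We can therefore divide $(t_0,t_1)$ into at most $1+S/\mu$ intervals, on each of which their total variation is at most $\mu$. Restrict $\mathbb A$ to one interval and extend it by zero. The jumps at the endpoints have mass at most $C\mu$, so \eqref{eq:serre} bounds the integral of $\rho^2$ over this interval by $C\mu^{4/3}$. Summing over the intervals gives the result.
\end{proof}

\section{Relaxation at bounded velocities}\label{sec:bulk}

\subsection{Convergence in measure}
We first show that, at most times, $f$ is close to $\M$ outside a set of small measure. This needs no information on the fast particles beyond the entropy.

\begin{proposition}\label{prop:measure}
Let $R\ge1$ and $0<\delta,\epsilon\le1$. There are at most $C(R/\delta\epsilon)^\kappa$ integers $j\ge0$ such that, for some $t\in[j,j+1]$,
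\[
\big|\{(x,v):|v|\le R,\ |w(t,x,v)|>2\delta\}\big|>\epsilon .
\]
\end{proposition}

\begin{proof}
In this proof, $\Lambda$ denotes any quantity of the form $C(R/\delta)^\kappa$. Let $0\le\chi\le1$ be a cutoff that equals $1$ on $B_R$ and is supported in $B_{2R}$. Set
\[
g=(|w|-\delta)_+,\qquad u=\chi^2g^2,\qquad\sigma(t,x)=\big|\{v\in B_{2R}:|w|>\delta\}\big|,\qquad U(t)=\iint u\,dxdv.
\]
By \eqref{eq:entropy} and Lemma \ref{lem:coef}, $U(t)+\int\alpha\sigma\,dx\le\Lambda$ at all times. Fix an integer $\tau\ge1$, and let $I=[j,j+\tau]$ be such that
\begin{equation}\label{eq:quiet}
\int_I\iint d\le\tau^{-3}.
\end{equation}

\step{I}{The truncation disperses.}
Integrating \eqref{eq:local} with $\zeta=\chi^2$ gives $\int_I\iint\chi^2\abar\nabla g\cdot\nabla g\le\Lambda\tau$. For $\zeta=1$ or $\zeta=v_i$, the chain rule also gives
\[
\int\zeta\,\T u\,dv=-2\int J\cdot\nabla\big(\zeta\chi^2g\,\mathrm{sgn}\,w\big)dv .
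\]
By \eqref{eq:entropy} and \eqref{eq:upper}, the $L^1(I\times\R^3)$ norm of this function is at most $\Lambda\tau^{1/2}\tau^{-3/2}$. It follows that $U$ oscillates by at most $\Lambda/\tau$ on $I$. It also follows, by Lemma \ref{lem:disp}, that $\int_I\int(\int u\,dv)^2\le\Lambda$. Applying this last bound with $(\delta/2,2R)$ in place of $(\delta,R)$, we obtain
\begin{equation}\label{eq:sigma2}
\int_I\int\sigma^2\,dxdt\le\Lambda .
\end{equation}

\step{II}{A dispersed truncation is small.}
Suppose that $\int\eta\,dv\le\delta_*^2$ at $(t,x)$. Then this point is nondegenerate and $\alpha\le C$. By \eqref{eq:entropy}, \eqref{eq:upper} and \eqref{eq:ell}, on $B_{2R}$ we have
\[
\abar\nabla f\cdot\nabla f=(J+F\bbar)\cdot\nabla f\le(d^{1/2}+\Lambda)(\abar\nabla f\cdot\nabla f)^{1/2},
\]
so that $|\nabla f|^2\le\Lambda(d+1)$. H\"older's and Sobolev's inequalities then give
\[
\int u\,dv\le\sigma^{2/3}\|\chi g\|_{L^6}^2\le\Lambda\Big(\int d\,dv+\sigma^{5/3}\Big).
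\]
At each time, the remaining points $x$ form a set of measure at most $H_0/\delta_*^2$. There we use $\int u\,dv\le\sigma$. Since $\int\sigma\,dx\le\Lambda$, we conclude that
\[
U(t)\le\Lambda\Big(\iint d+\|\sigma(t)\|_{L^2}^{4/3}+\|\sigma(t)\|_{L^2}\Big).
\]
Average over $I$, and use \eqref{eq:quiet}, \eqref{eq:sigma2} and the bound on the oscillation of $U$. We get $U\le\Lambda\tau^{-1/2}$ on all of $I$.

The measure in the statement is at most $\delta^{-2}U(t)$. It is therefore at most $\epsilon$ on $I$ for some $\tau\le C(R/\delta\epsilon)^\kappa$. By the entropy inequality, \eqref{eq:quiet} fails for at most $2H_0\tau^4$ integers $j$.
\end{proof}

\subsection{From measure to pointwise bounds}
For $z_0=(t_0,x_0)$, let $Q_r(z_0)=(t_0-r,t_0)\times B_r(x_0)$. From now on
\[
p=21/4 .
\]
The next result requires neither a pointwise upper bound on $\abar$ nor, when $v_0=0$, a lower bound. The iteration needs $p>5$, and Section \ref{sec:proof1} will need $p<16/3$.

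\begin{proposition}\label{prop:dg}
Let $t_0\ge2$, $v_0\in\R^3$, $r\ge1$, $\lambda=|v_0|+2r$ and $0<\delta\le\delta_*/2$. Suppose that $\|\alpha\|_{L^p(Q_2(z_0))}\le A$. Suppose also that either $v_0=0$, or almost every point of $Q_2(z_0)$ is nondegenerate. If
\[
\big|\{|w|>\delta\}\cap\big(Q_2(z_0)\times B_{2r}(v_0)\big)\big|\le c\,(\delta/\lambda A)^\kappa,
\]
then $|w|\le2\delta$ almost everywhere in $Q_1(z_0)\times B_r(v_0)$.
\end{proposition}

\begin{proof}
For $j\geq0$, let $\delta_j=(2-2^{-j})\delta$, $Q^j=Q_{1+2^{-j}}(z_0)$ and $B^j=B_{(1+2^{-j})r}(v_0)$. Set
\[
g_j=(|w|-\delta_j)_+,\qquad\sigma_j=\big|\{v\in B^j:g_j>0\}\big|,\qquad U_j=\int_{Q^j}(\gamma+\alpha^{1/2})\,\sigma_j\,dxdt .
\]
We write $\Lambda_j$ for any quantity of the form $C(2^j\lambda A/\delta)^\kappa$. Choose standard cutoffs $\vartheta_j(t,x)$ and $\xi_j(v)$ with values in $[0,1]$. They equal $1$ on $Q^{j+1}$ and $B^{j+1}$ respectively, and they vanish near the bottom and the side of $Q^j$ and near $\partial B^j$. Let $u_j=\vartheta_j\xi_j^2g_j^2$.

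\step{I}{Two gains of integrability.}
Multiplying \eqref{eq:local}, with $\zeta=\xi_j^2$, by $\vartheta_j$ and integrating gives
\begin{equation}\label{eq:cacc}
\sup_t\iint u_j+\int_{Q^j}\int\vartheta_j\xi_j^2\,\abar\nabla g_j\cdot\nabla g_j\le\Lambda_jU_j .
\end{equation}
Now use \eqref{eq:local} with $\zeta=\xi_j^2$ and with $\zeta=\xi_j^2v_i/\lambda$. Together with \eqref{eq:cacc}, this shows that the quantity $S$ of Lemma \ref{lem:disp}, computed for $u_j$, is at most $\Lambda_jU_j$. Since $g_j\ge2^{-j-1}\delta$ wherever $g_{j+1}>0$, that lemma yields
\begin{equation}\label{eq:gain1}
\int_{Q^{j+1}}\sigma_{j+1}^2\le\Lambda_jU_j^{4/3}.
\end{equation}
Let $\mathcal N$ be the set of nondegenerate points. Apply \eqref{eq:sobball} to $\xi_jg_j$, and bound the term containing $\nabla\xi_j$ by \eqref{eq:upper}. By \eqref{eq:cacc},
\begin{equation}\label{eq:gain2}
\int_{Q^{j+1}\cap\mathcal N}\gamma^{5/8}\sigma_{j+1}^{1/3}\le\Lambda_jU_j .
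\end{equation}

\step{II}{The iteration.}
Write $\sigma=\sigma_{j+1}$. Since $1\le\gamma\le\alpha$ and $\frac58\cdot\frac{13}{30}+\frac{5p}{36}=1$, we have
\[
(\gamma+\alpha^{1/2})\,\sigma\le2\,\big(\gamma^{5/8}\sigma^{1/3}\big)^{13/30}\,(\sigma^2)^{77/180}\,(\alpha^p)^{5/36}.
\]
The three outer exponents add up to $1$. By H\"older's inequality, \eqref{eq:gain1} and \eqref{eq:gain2}, the contribution of $\mathcal N$ to $U_{j+1}$ is at most
\[
\Lambda_jU_j^{\frac{13}{30}+\frac43\cdot\frac{77}{180}}=\Lambda_jU_j^{271/270}.
\]
Degenerate points matter only when $v_0=0$. At such a point $\sigma\ge|B_1|/2\ge1$, because $\delta_{j+1}\le\delta_*$. Hence $(\gamma+\alpha^{1/2})\sigma\le2\alpha\,\sigma^{2/p'}$, where $p'=21/17$. By \eqref{eq:gain1}, these points contribute at most $\Lambda_jU_j^{68/63}$.

Thus $U_{j+1}\le\Lambda_jU_j^{1+1/270}$ as long as $U_j\le1$. It follows that $U_j\to0$ provided $U_0\le c(\delta/\lambda A)^\kappa$. Since $U_0\le CA\lambda^3(\int_{Q^0}\sigma_0)^{1/p'}$, this is ensured by the hypothesis.
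\end{proof}

We now combine the two propositions. Define
\[
\B(\delta,R)=\Big\{(t,x):t>1,\ \esssup_{|v|\le R}|w(t,x,v)|>\delta\Big\}.
\]
The cylinders $Q_1(z_0)$ with $z_0\in\mathbb Z^4$ and $t_0\ge2$ cover $\{t>1\}$ up to a null set. We call such a $z_0$ \emph{$(\delta,R)$-bad} if $Q_1(z_0)\cap\B(\delta,R)$ has positive measure.

\begin{corollary}\label{cor:count}
Let $0<\delta\le\delta_*$ and $R,A\ge1$. There are at most $C(RA/\delta)^\kappa$ points $z_0$ that are $(\delta,R)$-bad and satisfy $\|\alpha\|_{L^p(Q_2(z_0))}\le A$.
\end{corollary}

\begin{proof}
For such a point, Proposition \ref{prop:dg} with $v_0=0$ shows that $\{|w|>\delta/2\}$ meets $Q_2(z_0)\times B_{2R}$ in a set of measure greater than $\epsilon=c(\delta/RA)^\kappa$. By Proposition \ref{prop:measure}, there are at most $C(RA/\delta)^\kappa$ possible values of $t_0$. Since $\iint w^2\le H_0$ at all times, each of them allows at most $C\delta^{-2}\epsilon^{-1}$ values of $x_0$.
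\end{proof}

\section{Moments of the fast particles}\label{sec:tail}

Fix an integer $n\ge16$, on which the constants may now depend. Since the gas has infinite mass, we estimate only its excess over a barrier. Let
\[
\omega=C_0\jv^{-n}\ge e^2\M^{1/2},\qquad h=(f-\omega)_+ ,
\]
with $C_0$ chosen large enough for the inequality to hold. On bounded time intervals $h$ has bounded support in $v$. By \eqref{eq:entropy},
\begin{equation}\label{eq:energy}
\sup_{t\geq0}\iint_{h>0}f\jv^2\,dxdv\le C.
\end{equation}
Hence all the moments of $h$ are finite on bounded time intervals, and the transport terms vanish when we integrate in $x$. We write
\[
\rho_L=\int_{L\le\jv<2L}h\,dv,\qquad\rho_{>r}=\int_{\jv\ge r}h\,dv .
\]

Let $5\le k\le n-10$ and $\theta\in\{0,1,3\}$, and introduce the weights
\[
\phi=\jv^k,\qquad\psi=\jv^{k+\theta-3}\le\phi .
\]
Let $K\ge4$ be a constant, to be fixed in Lemma \ref{lem:collision}. The rate of friction exerted by the slower particles is
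\[
\cR(v)=\jv^{-3}\int_{\js\le\jv/K}f_*\,dv_*\le C .
\]
We shall use the following functions of $(t,x)$. The first two are dissipations and the last two are errors:
\begin{align*}
\cF&=\int_{h>0}f\cR\phi\,dv,\qquad\qquad\cD=\int\psi\,\abar\nabla h\cdot\nabla h\,dv,\\
\cE&=\int h^2\cR\phi\,dv+\iint_{\js>\jv/K}\frac{hh_*\,\phi}{\jv^2|v-v_*|}\,dv_*dv+\int_{h>0}\frac f{\jv}\,dv,\\
\cW&=\sum_LL^{k+\theta-1/2}\rho_L^2+\int h\jv^{k-3/2}\rho_{>\jv/K}\,dv+\int h\jv^{k-3}\rho_{>\jv^{\theta/3}}\,dv .
\end{align*}
We denote the three terms of $\cE$ by $\cE_1$, $\cE_2$ and $\cE_3$. The first one accounts for the Pauli blocking of the friction.

\begin{lemma}\label{lem:collision}
Let $K$ be large enough, and let $\nu$ be the measure associated with $h$ in \eqref{eq:kato}. If $|\nabla^j\zeta|\le C\jv^{k-j}$ for $j\le2$, then $I[\zeta]=\int\zeta\,\T h\,dv+\int\zeta\,d\nu$ is a function of $(t,x)$, and
\begin{equation}\label{eq:I}
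|I[\zeta]|\le C(\cF+\cE),\qquad I[\phi]\le-\cF+C\cE .
\end{equation}
Moreover,
\begin{equation}\label{eq:I2}
\int\psi\,\T(h^2)\,dv+2\cD\le C\Big(\cE+\cW+\int h^3\psi\,dv\Big).
\end{equation}
\end{lemma}

\begin{proof}
On $\{h>0\}$ we have $f=h+\omega$ and $\omega<1$. Since $\omega\phi\le C\jv^{-10}$, we have $\int_{h>0}f\omega\phi\le C\cE_3$. By \eqref{eq:kato} and \eqref{eq:Y},
\[
I[\zeta]=\int_{h>0}\int(P_1+P_2)\,dv_*dv+8\pi\int_{h>0}f\omega(1-\omega)\zeta\,dv .
\]
Here $a$ and $b$ are evaluated at $z=v-v_*$, and
\begin{align*}
P_1&=h\big[F_*(a:\nabla^2\zeta+b\cdot\nabla\zeta)+(1-h-2\omega)f_*\,b\cdot\nabla\zeta\big],\\
P_2&=\zeta\big[F_*(a:\nabla^2\omega+b\cdot\nabla\omega)-(1-2\omega)f_*\,b\cdot\nabla\omega\big].
\end{align*}
The last integral in $I[\zeta]$ is at most $C\cE_3$ in absolute value. Also, $|P_1|\le C\phi\,hGf_*$ and $|P_2|\le C\phi\,\omega Gf_*$. We divide the pairs $(v,v_*)$ into three disjoint classes. They are \emph{slow} if $\js\le\jv/K$, \emph{near} if $|z|\le\frac12\min(\jv,\js)$, and \emph{far} otherwise.

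\step{I}{Slow pairs.}
Here $G\le C\jv^{-3}$, so these pairs contribute at most $C\cF$ to $|I[\zeta]|$. For $j=k$ and $j=-n$, comparing $a(z)$ and $b(z)$ with $a(v)$ and $b(v)$ gives
\[
a:\nabla^2\jv^j=\big(2j+O(K^{-1})\big)\jv^{j-3},\qquad b\cdot\nabla\jv^j=\big(-2j+O(K^{-1})\big)\jv^{j-3}.
\]
When $\zeta=\phi$, the leading terms containing $F_*$ cancel, and
\[
P_1+P_2\le f_*\jv^{k-3}\big[-2kh(1-h-2\omega)-2n\omega(1-2\omega)+Cf/K\big].
\]
Fix $K$ so that $C/K\le1$. The bracket is then at most $-f+C(h^2+f\omega)$. Thus the slow pairs contribute at most $-\cF+C(\cE_1+\cE_3)$ to $I[\phi]$.

\step{II}{Near and far pairs.}
We use $f_*\le h_*+\omega_*$ and the elementary bounds
\begin{equation}\label{eq:Gbounds}
\int_{\js>\jv/K}G\,\omega_*\,dv_*\le C\omega,\qquad\int G\,\omega\phi\,dv\le\frac C{\js},\qquad\int_{\rm near}G\,dv_*\le C .
\end{equation}
They show that the contribution of $P_2$ is at most $C\cE_3$ in absolute value. For far pairs $\jv\le3|z|$, so $G\le4\jv^{-2}|z|^{-1}$, and $P_1$ contributes at most $C(\cE_2+\cE_3)$. The same bound holds for the term of $P_1$ containing $a$ on near pairs.

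The remaining term is the drift on near pairs, whose kernel is more singular. Since $f_*=h_*+O(\omega_*)$,
\[
h\big[F_*+(1-h-2\omega)f_*\big]=hh_*(2-h-h_*)+O\big(h(\omega+\omega_*)\big).
\]
The error contributes at most $C\cE_3$, by \eqref{eq:Gbounds}. The main term and the set of near pairs are symmetric in $(v,v_*)$, while $b$ is odd. So the main term contributes
\[
\frac12\iint_{\rm near}hh_*(2-h-h_*)\,b(z)\cdot\big(\nabla\zeta(v)-\nabla\zeta(v_*)\big)\,dv_*dv .
\]
This is at most $C\cE_2$ in absolute value, because $|\nabla\zeta(v)-\nabla\zeta(v_*)|\le C|z|\jv^{k-2}$. We have proved \eqref{eq:I}.

\step{III}{The quadratic estimate.}
On $\{h>0\}$ we have $|Y_\omega|\le C\omega\Gamma$. By \eqref{eq:square}, the left-hand side of \eqref{eq:I2} is therefore at most $C\int hf\psi\,\Gamma\,dv$. The same division into three classes gives
\[
\Gamma\le C\Big(h+\omega+\cR+\int_{\rm near}Gh_*\,dv_*\Big)+C\jv^{-3}\rho_{>\jv/K}.
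\]
The last term contributes at most $C\cW$. The parenthesis is bounded, so all the terms that carry a factor $\omega$ contribute at most $C\cE_3$. We are left with
\[
\int h^3\psi\,dv+\int h^2\cR\psi\,dv+\iint_{\rm near}h^2h_*\,G\psi\,dv_*dv .
\]
The second integral is at most $\cE_1$. For the third, use $h^2h_*\le h^3+h_*^3$ and the fact that $\jv$ and $\js$ are comparable on near pairs. By \eqref{eq:Gbounds}, it is at most $C\int h^3\psi$.
\end{proof}

For a power of two $R\geq 4K$, let
\[
\delta_R=\min\Big(\delta_*,\,\inf_{B_R}(\omega-\M)\Big)>0,\qquad\B=\B(\delta_R,R).
\]
At a point outside $\B$ with $t>1$, the function $h$ vanishes on $B_R$, the point is nondegenerate, and
\begin{equation}\label{eq:friction}
\cR\ge c\jv^{-3}\quad\text{on }\{h>0\},
\end{equation}
with $c$ independent of $R$. For $T>1$, define
\[
Z(T)=\iint h(1)\,\phi\,dxdv+\int_1^T\!\!\int\Big[\cW+\one_\B\Big(1+\int h\psi\,dv\Big)\Big]dxdt .
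\]
This quantity is finite. Indeed, $\alpha$ is bounded on bounded time intervals, so $\B\cap\{t<T\}$ has finite measure by Corollary \ref{cor:count}.

\begin{proposition}\label{prop:tail}
There exist $R_0$ and $C$, independent of $k$, $\theta$, $T$ and $R\geq R_0$, such that
\begin{align}
\sup_{1\le t\le T}\iint h\phi\,dxdv&\le CZ(T),\label{eq:mom}\\
\int_1^T\!\!\int\rho_L^2\,dxdt&\le CL^{1-k}\mu_L^{1/3}Z(T),\qquad\text{where}\quad\mu_L=\sup_{1\le t\le T}\iint h\chi_L\,dxdv.\label{eq:shell}
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:collision}, there is $C_1$ such that
\begin{equation}\label{eq:sum}
\int\T(h\phi+h^2\psi)\,dv+\int\phi\,d\nu+\cF+\cD\le C_1\Big(\cE+\cW+\int h^3\psi\,dv\Big).
\end{equation}
We claim that, for $R$ large,
\begin{equation}\label{eq:absorb}
\cE+\int h^3\psi\,dv\le\frac1{2C_1}(\cF+\cD)+C\cW+C\one_\B\Big(1+\int h\psi\,dv\Big).
\end{equation}

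\step{I}{Reduction to the cubic term.}
Let $0<\epsilon<1$. Since $f\le1$, we have $\cR\le\jv^{-3}\big(C\jv^\theta+\rho_{>\jv^{\theta/3}}\big)$. With $h^2\le\epsilon h+\epsilon^{-1}h^3$, this gives
\[
\cE_1\le\epsilon\cF+C\epsilon^{-1}\Big(\int h^3\psi\,dv+\cW\Big).
\]
In $\cE_2$, split the integral at $|v-v_*|=\epsilon\jv^{-1/2}$ and use $h_*\le1$ on the inner part. This gives
\[
\cE_2\le C\epsilon^2\int h\jv^{k-3}dv+\epsilon^{-1}\cW .
\]
On $\B$, the three quantities $\int h\jv^{k-3}$, $\cE_3$ and $\int h^3\psi$ are at most $C(1+\int h\psi)$. So \eqref{eq:absorb} holds there once $\epsilon$ is small. Outside $\B$, \eqref{eq:friction} and $k\ge5$ give
\[
\int h\jv^{k-3}dv\le C\cF,\qquad\cE_3\le CR^{-3}\cF .
\]

\step{II}{The cubic term outside $\B$.}
Only shells with $L\ge R$ occur. Let $0<\epsilon'<1$. If $\rho_L^{2/3}\le\epsilon'L^{-5/3}$, then H\"older's inequality, the bound $h\le1$ and \eqref{eq:sobshell} give
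\[
\int_{L\le\jv<2L}h^3\,dv\le\rho_L^{2/3}\|\chi_Lh\|_{L^6}^2\le C\epsilon'\int_{\supp\chi_L}\big(\abar\nabla h\cdot\nabla h+L^{-3}h\big)dv .
\]
Otherwise, the left-hand side is at most $\rho_L\le\epsilon'^{-3/2}L^{5/2}\rho_L^2$. Multiplying by $L^{k+\theta-3}$ and summing over $L$, we get
\[
\int h^3\psi\,dv\le C\epsilon'(\cD+\cF)+C\epsilon'^{-3/2}\cW .
\]
We choose $\epsilon$ small, then $\epsilon'$ small and $R_0$ large. This proves \eqref{eq:absorb}.

\step{III}{Conclusion.}
Insert \eqref{eq:absorb} in \eqref{eq:sum} and integrate. We obtain \eqref{eq:mom}, as well as
\[
\int_{(1,T)\times\R^6}\phi\,d\nu+\int_1^T\!\!\int(\cF+\cD+\cE)\,dxdt\le CZ(T).
\]
Now apply \eqref{eq:I} with $\zeta=L^k\chi_L$ and $\zeta=L^{k-1}v_i\chi_L$. For $u=h\chi_L$ and $\lambda=4L$, the quantity $S$ of Lemma \ref{lem:disp} is then at most $CL^{-k}Z(T)$. By \eqref{eq:mom}, so is $\mu_L$. That lemma gives \eqref{eq:shell}.
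\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

Let $m\ge4$. The integer $n$ will be fixed in terms of $m$ in Section \ref{sec:pointwise}. The constants may now also depend on an upper bound for $\|f_0\|_{n+1}$. By Lemma \ref{lem:growth}, there is $V\le C$ such that $h=0$ for $t\le1$ and $\jv\ge V$. By \eqref{eq:energy}, the first term of $Z(T)$ is then at most $C$. We write
\[
X_L=\|\rho_L\|_{L^2((1,T)\times\R^3)} .
\]

\subsection{Closing the estimates}
Take $k=5$, $\theta=0$ and an integer $T\ge2$. Write $Z=Z(T)$ and $\B_T=\B\cap\{t<T\}$. By \eqref{eq:energy} we have $\mu_L\le CL^{-2}$, so \eqref{eq:shell} gives
\begin{equation}\label{eq:X5}
X_L\le CL^{-7/3}Z^{1/2},\qquad\|\rho_{>r}\|_{L^2((1,T)\times\R^3)}\le Cr^{-7/3}Z^{1/2}\quad(r\ge1/K).
\end{equation}

\step{I}{The bad set controls the fast particles.}
In $\cW$, consider first the terms with $L\ge R$ and the integrals over $\jv\ge R$. By \eqref{eq:X5} and the Cauchy-Schwarz inequality, their integral in $(t,x)$ is at most
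\[
CZ\sum_{L\ge R}\big(L^{9/2-14/3}+L^{7/2-14/3}+L^{2-7/3}\big)\le CR^{-1/6}Z .
\]
The rest of $\cW$ vanishes outside $\B$, and it is at most $C_R(1+\int h\psi\,dv)$. Moreover,
\[
\int_{\B_T}\int h\psi\le C|\B_T|^{1/2}\sum_LL^2X_L\le C|\B_T|^{1/2}Z^{1/2}.
\]
Altogether,
\[
Z\le C+CR^{-1/6}Z+C_R\big(|\B_T|+|\B_T|^{1/2}Z^{1/2}\big),
\]
where $C$ does not depend on $R$. We fix $R\ge R_0$ with $CR^{-1/6}\le1/2$ and obtain
\begin{equation}\label{eq:loop1}
Z\le C_2(1+|\B_T|).
\end{equation}

\step{II}{The fast particles control the bad set.}
For a power of two $L_1\ge V$, let $\alpha_1=\int_{\jv\ge L_1}h\jv^{-1}dv$. Then $\alpha\le CL_1^2+\alpha_1$, and $\alpha_1=0$ for $t\le1$. The Pauli bound gives $\rho_L\le CL^3$. Hence, by \eqref{eq:X5},
\[
\int_1^T\!\!\int(\rho_L/L)^p\le CL^{2p-6}X_L^2\le CL^{2p-32/3}Z=CL^{-1/6}Z .
\]
Summing the $L^p$ norms over $L\ge L_1$, we find
\begin{equation}\label{eq:alpha1}
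\int_0^T\!\!\int\alpha_1^p\,dxdt\le CL_1^{-1/6}Z .
\end{equation}
Consider the $(\delta_R,R)$-bad points $z_0$ with $t_0\le T$. Those with $\|\alpha_1\|_{L^p(Q_2(z_0))}>1$ number at most $CL_1^{-1/6}Z$, by \eqref{eq:alpha1}. The others number at most $CL_1^\kappa$, by Corollary \ref{cor:count}. Therefore
\begin{equation}\label{eq:loop2}
|\B_T|\le CL_1^\kappa+C_3L_1^{-1/6}Z ,
\end{equation}
with $C_3$ independent of $L_1$.

Fix $L_1$ so that $C_2C_3L_1^{-1/6}\le1/2$. Since $Z$ is finite, \eqref{eq:loop1} and \eqref{eq:loop2} give $Z(T)\le C$ for every $T$. By \eqref{eq:alpha1}, we then have
\begin{equation}\label{eq:alphaunif}
\|\alpha\|_{L^p(Q_2(z_0))}\le C\qquad\text{for all }z_0\text{ with }t_0\geq2 .
\end{equation}
Corollary \ref{cor:count} now counts all the bad points. For every $0<\delta\le\delta_*$ and $R'\ge1$,
\begin{equation}\label{eq:count}
\#\{z_0:z_0\text{ is }(\delta,R')\text{-bad}\}\le C(R'/\delta)^\kappa .
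\end{equation}
In particular $|\B|\le C$. Moreover, up to a null set, $\B\subset\mathcal I\times\R^3$, where $\mathcal I$ is a union of at most $C$ intervals $[j,j+1]$.

\subsection{Higher moments}
We keep $R$ fixed and prove by induction that, for $k=5,\,5+\frac1{10},\dots,n-10$,
\begin{equation}\label{eq:ind}
\sup_{t\ge1}\iint h\jv^k\,dxdv\le C,\qquad X_L\le CL^{1/2-2k/3}\quad\text{for all }T .
\end{equation}
By Proposition \ref{prop:tail}, it is enough to bound $Z(T)$ for the exponent $k$ and one value of $\theta$. Indeed, \eqref{eq:mom} then gives $\mu_L\le CL^{-k}$, which we insert in \eqref{eq:shell}. In particular, \eqref{eq:ind} holds for $k=5$.

Assume \eqref{eq:ind} for some $k<n-10$. Consider $Z$ for the exponent $k+\frac1{10}$, with $\theta=1$ if $k<11$ and $\theta=3$ if $k\ge11$. By the Cauchy-Schwarz inequality,
\[
\int_1^T\!\!\int\cW\le C\sum_L\big(L^{e_1}+L^{e_2}+L^{e_3}\big),
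\]
where
\[
e_1=\theta+\frac35-\frac k3,\qquad e_2=-\frac25-\frac k3,\qquad e_3=k-\frac{29}{10}-\Big(\frac{2k}3-\frac12\Big)\Big(1+\frac\theta3\Big).
\]
We have $e_1\le-\frac1{15}$ in both cases. We have $e_3=\frac k9-\frac{67}{30}<-1$ when $\theta=1$, and $e_3=-\frac k3-\frac{19}{10}$ when $\theta=3$. So the sum converges. Since $\psi\le\phi$, \eqref{eq:mom} gives
\[
Z(T)\le C+C\int_{\mathcal I\cap(1,T)}Z(t)\,dt .
\]
As $|\mathcal I|\le C$, Gronwall's lemma bounds $Z(T)$ uniformly in $T$. This completes the induction.

\subsection{Pointwise bounds}\label{sec:pointwise}
Let $t_0\ge3$ be an integer such that $(t_0-2,t_0)$ does not meet $\mathcal I$. This excludes at most $C$ integers. For any $x_0$, almost every point of $Q_2(z_0)$ is nondegenerate. We apply Proposition \ref{prop:dg} with $|v_0|$ large, $r=1$ and $\delta=|v_0|^{-m}$, using \eqref{eq:alphaunif}.

If $n>m$ and $|v_0|$ is large, then $\M\le\omega\le\delta/2$ on $B_2(v_0)$. There, $|w|>\delta$ implies $h>\delta/2$. By \eqref{eq:ind} with $k=n-10$,
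\[
\big|\{|w|>\delta\}\cap\big(Q_2(z_0)\times B_2(v_0)\big)\big|\le C|v_0|^{m+10-n}.
\]
The proposition requires this measure to be at most $c|v_0|^{-\kappa(m+1)}$, and the exponent $\kappa$ does not depend on $n$. We therefore fix $n\ge m+11+\kappa(m+1)$. The requirement is then met for $|v_0|\ge C$. Hence $\|f(t)\|_m\le C$ for $t\in[t_0-1,t_0]$, where continuity in time lets us pass from almost every $t$ to every $t$.

Every $t\geq0$ is at most $C$ later than either $0$ or a time in one of these intervals. Lemma \ref{lem:growth} thus gives
\begin{equation}\label{eq:uniform}
\sup_{t\ge0}\|f(t)\|_m\le C .
\end{equation}

It remains to prove the decay. Let $s_j=\sup_{j\le t\le j+1}\|w(t)\|_0\le1$, and let $0<\delta\le\delta_*$. By \eqref{eq:uniform}, $|w|\le\delta$ for $|v|\ge R'=C/\delta$. So if $j\ge1$ and $s_j>\delta$, there is a $(\delta,R')$-bad point with $t_0=j+1$. By \eqref{eq:count},
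\[
\#\{j:s_j>\delta\}\le C\delta^{-2\kappa},
\]
and hence $\sum_js_j^{2\kappa+1}\le C$. Finally, for any $m\geq0$ we have $\|w\|_m^2\le\|w\|_0\|w\|_{2m}$. Using \eqref{eq:uniform} with $\max(2m,4)$ in place of $m$, we obtain \eqref{eq:main} with $q=4\kappa+2$ and $m'=n+1$. \qed

\section{Proof of Theorem \ref{thm:exist}}\label{sec:proof2}

We use two results of Golding and Henderson, whose normalization of the kernel differs from ours by a dilation of $(t,x)$. Both concern data with values in $[0,1]$ that satisfy $\delta\le f_0\le1-\delta$ on a set $B_r(x_0)\times B_r(v_0)$.
\begin{enumerate}
\item[(A)] \cite[Theorem 1.4]{GH}. On $\mathbb T^3_x\times\R^3_v$, if $\|f_0\|_m<\infty$ for all $m$, there is a global solution with values in $[0,1]$. It is of Schwartz class for $t>0$, it tends to $f_0$ in $L^1$ as $t\to0$, and it satisfies \eqref{eq:GH} for all $m>2$.
\item[(B)] \cite[Theorem 1.3]{GH}. On $\R^3_x\times\R^3_v$, if $\|f_0\|_m<\infty$ for some $m>2$, every classical solution satisfies $c\le f\le1-c$ on $[t_0,T]\times B_R(x_0)\times B_R(v_0)$, for any $0<t_0\le T$ and $R>0$. The constant $c>0$ depends only on $v_0,t_0,T,R,r,\delta,m$ and $\|f_0\|_m$.
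\end{enumerate}
The equation is invariant under $f\mapsto f(t,\ell x,\ell v)$, so (A) holds for any period. Let $f^\ell$ be the solution whose data is the periodic extension of $f_0$ from $[-\ell,\ell)^3\times\R^3$, with $\ell$ large. We regard $f^\ell$ as a solution on $\R^6$. Lemma \ref{lem:growth} applies to it. Hence the norms $\|f^\ell(t)\|_m$, and with them the coefficients, are bounded on bounded time intervals uniformly in $\ell$.

\step{I}{Uniform ellipticity.}
Consider the barrier
\[
\omega=\delta\big(1-\Lambda t-r^{-2}|v-v_0|^2-r^{-2}|x-x_0-tv|^2\big),\qquad\T\omega=-\delta\Lambda .
\]
On $\{\omega>0\}\cap\{0\le t\le1\}$, both $|Y_\omega|$ and $|Y_{1-\omega}|$ are bounded independently of $\ell$ and $\Lambda$. For $\Lambda$ large, we apply \eqref{eq:kato} to $(f^\ell-\omega)_-$ and to $(f^\ell-1+\omega)_+$. The integrals of these compactly supported functions are nonincreasing and vanish at $t=0$. Thus $\omega\le f^\ell\le1-\omega$.

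Consequently, for all small $t_1>0$, we have $\delta/2\le f^\ell(t_1)\le1-\delta/2$ on a product of balls that does not depend on $\ell$. Apply (B) starting from $t_1$. On every compact subset of $(0,\infty)\times\R^6$, we get $c\le f^\ell\le1-c$ uniformly in $\ell$. The proof of \eqref{eq:ell} then shows that the diffusion matrices are uniformly elliptic on such sets.

\step{II}{Passage to the limit.}
By \eqref{eq:square} with $\omega=0$, the gradients $\nabla f^\ell$ and the fluxes $J^\ell$ are bounded in $L^2_{loc}((0,\infty)\times\R^6)$. The velocity averages of $f^\ell$ are therefore compact; see \cite[Theorem 3]{S2}. Together with the bound on $\nabla f^\ell$, this gives a subsequence that converges to some $f$ in $L^2_{loc}$ and almost everywhere. Since the coefficients are bounded, $f^\ell$ is equicontinuous on $[0,T]$ with values in $\mathcal D'(\R^6)$. So $f^\ell(t)\rightharpoonup f(t)$ for every $t$, and $f$ is weakly continuous with $f(0)=f_0$. The uniform decay in $v$ gives the convergence of the coefficients. Thus $f$ satisfies conditions (1) and (2) of Definition \ref{def}.

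For $t>0$, strong continuity in time follows from the mollification argument that gives the chain rule. For $0\le\chi\in C_c^\infty(\R^6)$ and $t\le1$, \eqref{eq:square} gives
\[
\iint\chi\,f^\ell(t)^2\le\iint\chi f_0^2+C_\chi t .
\]
This inequality passes to the limit, and it implies strong continuity at $t=0$.

Finally, the $H$-theorem for $f^\ell$ gives condition (3) with the integrals in $x$ restricted to $[-\ell,\ell)^3$, and with $H_0$ on the right-hand side. The entropy is weakly lower semicontinuous because $\eta$ is convex in $f$. The dissipation is the squared $L^2$ norm of
\[
\sqrt{FF_*\,a(v-v_*)}\,\Big(\frac{\nabla f}F-\frac{\nabla_{v_*}f_*}{F_*}\Big).
\]
By Step I, the corresponding expression for $f^\ell$ converges weakly in $L^2$ on compact subsets of $\{t>0,\ v\ne v_*\}$. Hence condition (3) holds for $f$. \qed

\end{document}
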